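\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\del}{\partial}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathbf c}
\newcommand{\bcc}{\bar{\mathbf c}}
\newcommand{\hh}{\mathfrak h}
\newcommand{\ee}{\mathfrak e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Non-uniqueness for the Maxwell--Stefan system]{Non-uniqueness of weak solutions for the Maxwell--Stefan system and sharp conditions for uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that weak solutions of the Maxwell--Stefan system are in general not unique. For three species, in every dimension $d\ge2$ and for an open set of diffusion coefficients, we construct initial data that give rise to a continuum of solutions. These solutions are bounded away from zero, are smooth for $t>0$, and have fluxes of size $O(t^{-1/2})$. The proof uses a fingering instability to carry a perturbation through infinitely many scales. In the opposite direction, for any number of species, a weak solution that is uniformly close to a continuous function is the only one with its data. Consequently, continuous data determine the weak solution for a short time, with no hypothesis on the fluxes.
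\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Maxwell--Stefan equations are the standard model for diffusion in a mixture whose components interact by pairwise friction. They have local strong solutions \cite{Bo11,HMPW} and global weak solutions \cite{JS}. Whether a weak solution is determined by its initial data has been an open question. Georgiadis, Kim and Tzavaras \cite{GKT} proved that two weak solutions with the same data agree if both have bounded fluxes. We prove that without an additional hypothesis the answer is negative, already for three species.

The unknowns are the concentrations $\cc=(c_1,\dots,c_n)$, with values in the simplex $\Sigma=\{c_i\ge0,\ \sum_ic_i=1\}$, and the fluxes $J=(J_1,\dots,J_n)$. On the torus $\T^d=\R^d/\Z^d$, $d\ge2$, they satisfy
\begin{gather}
\del_tc_i+\diver J_i=0,\qquad \cc(\cdot,0)=\cc^0,\label{mass}\\
-\nabla c_i=\sum_{j\ne i}\frac{c_jJ_i-c_iJ_j}{D_{ij}},\qquad \sum_{i=1}^nJ_i=0,\label{MS}
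\end{gather}
with constant coefficients $D_{ij}=D_{ji}>0$.

For general coefficients, the known uniqueness results are conditional. Weak--strong uniqueness was obtained in \cite{HJT} by the relative entropy method. The theorem of \cite{GKT} uses renormalized solutions and a shifted, symmetrized relative entropy. Geltner, Heitzinger and J\"ungel \cite{GHJ} require only an integrability condition on the gradient of one of the two solutions; we return to their exponents in section \ref{sec:disc}. Bothe recently constructed global strong solutions from regular data on bounded domains, for additive friction coefficients \cite{BoA} and for all ternary mixtures \cite{BoT}. Non-uniqueness is known for some cross-diffusion systems with drifts and a degenerate diffusion matrix \cite{CJSY,EP}. System \eqref{mass}--\eqref{MS}, in contrast, is uniformly parabolic and has no external field.

Our construction is based on viscous fingering \cite{ST,TH}. If $D_{12}$ is small, species $1$ and $2$ move through species $3$ like a single fluid through a porous medium, with a viscosity that depends on their proportion. We choose planar data that push a planar mixing layer in its unstable direction during a sequence of pulses accumulating at $t=0$. Each pulse amplifies a perturbation, whose quadratic self-interaction then seeds the next, larger scale.

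The idea of obtaining non-uniqueness from an instability at the critical scaling is taken from the theory of the Navier--Stokes equations \cite{JiSv,ABC}. So is the use of lacunary data and of a quadratic transfer from high to low frequencies, which follows Coiculescu and Palasek \cite{CP}. The variables for the ternary system come from \cite{BoT}.

Section \ref{sec:formal} introduces these variables and describes the mechanism formally. The results are stated in section \ref{sec:results}, and those on uniqueness are proved in section \ref{sec:unique}. We construct the planar layer in section \ref{sec:planar} and analyze a model for one pulse in section \ref{sec:model}. Section \ref{sec:reduction} reduces the full system to this model, and section \ref{sec:proof} completes the proof of non-uniqueness. The hypotheses are discussed in section \ref{sec:disc}.

\section{The ternary system and the formal mechanism}\label{sec:formal}

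\subsection{A change of variables}
Let $n=3$ and $(f_1,f_2,f_3)=(D_{23}^{-1},D_{13}^{-1},D_{12}^{-1})$, and assume $f_1<f_2<f_3$. Following \cite{BoT}, we write
\begin{equation}\label{roots}
c_i=\frac{(f_i-a)(f_i-b)}{N_i},\qquad N_i=\prod_{l\ne i}(f_i-f_l).
\end{equation}
The $c_i$ add up to one, and they are positive if $f_1<a<f_2<b<f_3$. Set $\sigma=a+b$ and $z=ab/(a+b)$. Every solution of
\begin{equation}\label{sz}
\del_t\sigma+\diver j=0,\qquad \del_t(\sigma z)=\Delta\sigma,\qquad j=-\frac{\nabla\sigma}{z}+\nabla\ln(\sigma z)
\end{equation}
yields a solution of \eqref{mass}--\eqref{MS}, with $J_i=-(f_ij+\nabla\sigma)/N_i$. Indeed, \eqref{mass} and $\sum J_i=0$ are immediate. Since $\sum f_lc_l=\sum f_l-\sigma$ and $\sum f_lJ_l=-j$, the friction term in \eqref{MS} equals
\[
(\sigma-f_i)J_i-c_ij=N_i^{-1}\big(f_i\nabla\sigma-\sigma\nabla\sigma-\sigma zj\big)=-\nabla c_i .
\]
In terms of $a$ and $b$, system \eqref{sz} reads
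\begin{equation}\label{ab}
b\,\del_ta-\Delta a=-(a\,\del_tb-\Delta b)=\frac{a^2+b^2}{ab(b-a)}\nabla a\cdot\nabla b .
\end{equation}
As observed in \cite{BoT}, both $a$ and $b$ therefore obey the maximum principle.

For a small parameter $\eps>0$ we put
\[
z=\eps^4\zeta,\qquad \zeta=1+\eps\theta,\qquad \sigma^{-1}=1+\eps p .
\]
Then \eqref{sz} is equivalent to
\begin{equation}\label{sys}
\begin{aligned}
\del_t\sigma+\diver j&=0,&\qquad \zeta j&=-\eps^{-4}\nabla\sigma+\eps\,\mathsf s,\\
\del_t(\sigma\theta)+\diver(\theta j)&=\diver\mathsf s,& \mathsf s&=\nabla\theta+\eps^{-1}\zeta\nabla\ln\sigma .
\end{aligned}
\end{equation}
This system is invariant under parabolic rescaling.

\subsection{Fingering}
This subsection is motivation only. The variable $\theta$ has diffusivity about $1$, and $p$ has diffusivity about $\eps^{-4}$. Take a solution $(\bar\theta,\bar p)$ that depends only on $x_1$ and $t$, where $\bar\theta$ starts from a unit jump. In a frame moving with the layer, $\del_1\bar\theta$ is close to the heat kernel $h$. Across the layer, $\eps^{-2}\del_1\bar p$ is close to a function $g(t)$, which we can shape through the data for $p$. As $\eps\to0$, a two-dimensional perturbation $\varphi$ of $\bar\theta$ formally satisfies
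\begin{equation}\label{formal}
\del_t\varphi=\Delta\varphi+ghR_1\varphi+\diver(g\varphi R\varphi),
\end{equation}
where $R=(R_1,R_2)$ is the Fourier multiplier with symbol
\[
R(\xi)=|\xi|^{-2}(\xi_2^2,\,-\xi_1\xi_2),\qquad R(0)=0 .
\]

A pulse of $g$ amplifies a dipole of size $\delta$ by a large factor $G$. Because $\int\varphi R_1\varphi=\int|R\varphi|^2$, the last term of \eqref{formal} then creates a new dipole of size about $G^2\delta^2$. When the diffusion length has grown by a large factor $\lambda$, the amplified wave has decayed and the new dipole has size $\lambda^{-3}G^2\delta^2$. If $G\gg\lambda^3$, the map $\delta\mapsto\lambda^{-3}G^2\delta^2$ has a nonzero fixed point with $G\delta\ll1$. A perturbation of this size can come from arbitrarily small scales while remaining weakly nonlinear.

\section{Description of results}\label{sec:results}

\begin{definition}\label{def}
A weak solution on $[0,T]$ is a $\Sigma$-valued function $\cc\in C([0,T];L^2(\T^d))\cap L^2(0,T;H^1(\T^d))$, with fluxes $J\in L^2(\T^d\times(0,T))$, that satisfies \eqref{mass} in the sense of distributions and \eqref{MS} almost everywhere.
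\end{definition}

The definition in \cite{GKT} asks that $\nabla\sqrt{c_i}$ and $J_i/\sqrt{c_i}$ be square integrable. This holds automatically for the solutions in our main theorem, because they are bounded away from zero.

\begin{theorem}\label{main}
Let $d\ge2$, $n=3$ and $D_{13}\ne D_{23}$. There is $D_*=D_*(D_{13},D_{23})>0$ such that the following holds whenever $0<D_{12}<D_*$. There exist initial data $\cc^0=\cc^0(x_1)$, smooth outside $\{x_1=0\}$, for which \eqref{mass}--\eqref{MS} has a continuum of distinct global weak solutions. Each of them satisfies:
\begin{itemize}
\item[(i)] $\cc\in C^\infty(\T^d\times(0,\infty))$ and $\inf c_i>0$ for $i=1,2,3$;
\item[(ii)] $\|J(t)\|_{L^\infty}\le Ct^{-1/2}$ for $0<t\le1$;
\item[(iii)] $J\in L^2(0,1;L^\beta(\T^d))$ for every $\beta<\infty$.
\end{itemize}
\end{theorem}

By the chain rule these solutions are renormalized solutions and satisfy the entropy equality; compare \cite{GKT,BGT}. Neither property, therefore, selects a solution. For $n=2$ the system is the heat equation, so the number of species in Theorem \ref{main} is minimal. Non-uniqueness for every $n>3$ follows by setting $c_4=\dots=c_n=0$, or, with positive concentrations, by splitting species $3$ into identical copies.

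The next two statements show that the discontinuity of the data and the rate in (ii) are essential.

\begin{theorem}\label{unique}
Let $n$ and the $D_{ij}$ be arbitrary. There is $\eta>0$, depending only on $n$, $d$ and the $D_{ij}$, with the following property. Let $\bcc$ be a weak solution on $[0,T]$ such that either
\begin{itemize}
\item[(a)] $\|\bcc-v\|_{L^\infty}<\eta$ for some continuous $v:\T^d\times[0,T]\to\R^n$, or
\item[(b)] $\bar J\in L^\alpha(0,T;L^\beta(\T^d))$ with $2/\alpha+d/\beta=1$ and $d<\beta\le\infty$.
\end{itemize}
Then every weak solution $\cc$ satisfies $\|\cc(t)-\bcc(t)\|_{L^2}\le C\|\cc^0-\bcc^0\|_{L^2}$ on $[0,T]$, with $C$ independent of $\cc$.
\end{theorem}

\begin{corollary}\label{cont}
If $\cc^0$ is continuous, there is $T_*>0$ such that all weak solutions with data $\cc^0$ coincide on $[0,T_*]$.
\end{corollary}

Case (a) assumes nothing about derivatives. It contains the uniqueness theorem of \cite{GKT}, since a solution with bounded fluxes is continuous. Case (b) is what the argument of \cite{GHJ} gives, and we include it for comparison. It shows that $J\in L^2_tL^\infty_x$ implies uniqueness, and Theorem \ref{main} shows that neither of these two exponents can be lowered.

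\section{Proof of the uniqueness results}\label{sec:unique}

We use the shifted entropy of \cite{GKT},
\[
\hh(\cc)=\sum_i(c_i+\delta_0)\ln(c_i+\delta_0),\qquad \hh(\cc|\bcc)=\hh(\cc)-\hh(\bcc)-\hh'(\bcc)\cdot(\cc-\bcc).
\]
On $\Sigma\times\Sigma$, $\hh(\cc|\bcc)$ is comparable to $|\cc-\bcc|^2$. Write \eqref{MS} as $-\nabla\cc=\mathsf B(\cc)J$, and let $\Sigma_0=\{J\in\R^n:\sum J_i=0\}$. The following lemma is proved in \cite{BRZ,GHJ} for a different regularization of the entropy.

\begin{lemma}\label{coercive}
The map $\mathsf B(\cc):\Sigma_0\to\Sigma_0$ has an inverse $\mathsf A(\cc)$, which is smooth on $\Sigma$. If $\delta_0>0$ is small, there is $\kappa>0$ such that $\xi\cdot\hh''(\cc)\mathsf A(\cc)\xi\ge\kappa|\xi|^2$ for $\cc\in\Sigma$ and $\xi\in\Sigma_0$.
\end{lemma}

\begin{proof}
Let $\tilde c_i=c_i+\delta_0$ and $J\in\Sigma_0$. Then
\[
\sum_i\frac{J_i(\mathsf B(\tilde\cc)J)_i}{\tilde c_i}=\sum_{i<l}\frac{\tilde c_i\tilde c_l}{D_{il}}\Big(\frac{J_i}{\tilde c_i}-\frac{J_l}{\tilde c_l}\Big)^2\ge\frac1{\max D_{il}}\sum_i\frac{J_i^2}{\tilde c_i}.
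\]
Since $\mathsf B$ is linear in $\cc$, replacing $\mathsf B(\tilde\cc)$ by $\mathsf B(\cc)$ changes the left side by at most $C\delta_0|J|\sum|J_i|/\tilde c_i\le C\sqrt{\delta_0}\sum J_i^2/\tilde c_i$. For small $\delta_0$, the form $J\cdot\hh''(\cc)\mathsf B(\cc)J$ is thus uniformly positive on $\Sigma_0$. Both claims follow.
\end{proof}

Hence $\del_t\cc=\diver(\mathsf A(\cc)\nabla\cc)$, and $|J|$ is comparable to $|\nabla\cc|$. Weak solutions are bounded and belong to $L^2_tH^1_x\cap H^1_tH^{-1}_x$, so mollification justifies the chain rule in the computations below.

\begin{proof}[Proof of Theorem \ref{unique}]
Let $w=\cc-\bcc$, $X=|\nabla w|$ and $Y=|w||\nabla\bcc|$. We regard $E=\hh(\bcc+w|\bcc)$ as a function of $(w,\bcc)$. Its partial derivatives satisfy $E_w=O(|w|)$, $E_{\bcc}=O(|w|^2)$, and
\[
\nabla E_w=\hh''(\cc)\nabla w+O(Y),\qquad |\nabla E|+|\nabla E_{\bcc}|\le C|w|(X+Y).
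\]
Moreover $\del_tw=\diver F$ with $F=\mathsf A(\cc)\nabla w+O(Y)$.

(a) After projecting onto $\Sigma$ and mollifying, we may assume that $v$ is smooth and $\Sigma$-valued. In the spirit of the weighted distance of J\"ager and Kaul \cite{JK}, we introduce the weight $\omega=1+\eta^{-1}\hh(\bcc|v)$, where $\eta\le1$. Below, $C$ is independent of $\eta$ and $v$, while $C'$ may depend on both. We have
\[
1\le\omega\le C,\qquad|\omega_{\bcc}|\le C,\qquad|\nabla\omega|\le C|\nabla\bcc|+C',\qquad
|\nabla\omega_{\bcc}-\eta^{-1}\hh''(\bcc)\nabla\bcc|\le C'.
\]
We apply Lemma \ref{coercive} to the terms containing $\omega\nabla E_w$ and $E\nabla\omega_{\bcc}$, and obtain
\begin{align*}
\frac{d}{dt}\int\omega E&=\int E\,\omega_v\cdot\del_tv-\nabla(\omega E_w):F-\nabla(\omega E_{\bcc}+E\omega_{\bcc}):\mathsf A(\bcc)\nabla\bcc\\
&\le\int-\kappa X^2-\frac{Y^2}{C\eta}+C(XY+Y^2)+C'|w|(X+Y+|w|).
\end{align*}
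For small $\eta$ the right side is at most $C'\int|w|^2$, and Gr\"onwall's lemma applies.

(b) With $\omega=1$, the same computation gives $\frac d{dt}\int E\le\int(-\frac\kappa2X^2+CY^2)$. By the H\"older and Gagliardo--Nirenberg inequalities,
\[
\|Y\|_{L^2}\le C\|\nabla\bcc\|_{L^\beta}\|w\|_{L^2}^{1-d/\beta}\|w\|_{H^1}^{d/\beta}.
\]
Young's inequality then yields $\frac d{dt}\int E\le C(1+\|\nabla\bcc\|_{L^\beta}^\alpha)\int E$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cont}]
Extend $\cc$ periodically to $\R^d$. For a constant $m\in\Sigma$ and a weight $\omega(x,t)\ge0$, Lemma \ref{coercive} gives
\begin{equation}\label{cacc}
\frac d{dt}\int\omega\,\hh(\cc|m)+\frac\kappa2\int\omega|\nabla\cc|^2\le C\int\Big(|\del_t\omega|+\frac{|\nabla\omega|^2}\omega\Big)|\cc-m|^2 .
\end{equation}
Let $\Phi(r)$ be the mean square oscillation of $\cc$ on $Q_r=B_r(x_0)\times(t_0-r^2,t_0)$. As in partial regularity theory (see \cite{BRZ}), there are $\vartheta\in(0,\frac14)$ and $\Phi_0>0$ such that
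\begin{equation}\label{excess}
\Phi(r)\le\Phi_0\quad\Longrightarrow\quad\Phi(\vartheta r)\le\tfrac14\Phi(r).
\end{equation}
To see this, rescale to $r=1$ and consider solutions $\cc_l$ with oscillations $\Phi_l(1)\to0$ and means $m_l\to m$. By \eqref{cacc} and the Aubin--Lions lemma, a subsequence of $(\cc_l-m_l)/\sqrt{\Phi_l(1)}$ converges in $L^2(Q_{1/2})$ to a solution of $\del_tu=\mathsf A(m)\Delta u$. By Lemma \ref{coercive} and interior estimates for constant coefficients, the mean square oscillation of $u$ on $Q_\vartheta$ is at most $C\vartheta^2$. If $C\vartheta^2<\frac14$, then \eqref{excess} follows by contradiction.

Now take $r=\sqrt{t_0}$, $m=\cc^0(x_0)$ and $\omega=\exp(-\sqrt{1+|x-x_0|^2/r^2})$ in \eqref{cacc}. By Gr\"onwall's lemma, the mean of $|\cc-m|^2$ on $Q_r$ tends to zero as $t_0\to0$, uniformly in $x_0$ and in the solution. Iterating \eqref{excess} at Lebesgue points $(x_0,t_0)$ gives $\|\cc-\cc^0\|_{L^\infty(\T^d\times(0,T_*))}<\eta$ for small $T_*$. Theorem \ref{unique}(a) applies.
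\end{proof}

\section{The planar layer}\label{sec:planar}

It suffices to prove Theorem \ref{main} for $d=2$, since the solutions can be taken constant in the remaining variables. From now on $d=2$.

\subsection{Smooth solutions}

\begin{lemma}\label{smooth}
Let $K>0$, and let $\eps$ be small depending on $K$. Smooth data on $\T^2$ at time $t_0$ with $|\theta|,|p|\le K$ generate a unique global smooth solution of \eqref{sys}. It depends continuously on the data and satisfies
\[
|\theta|,|p|\le K+1,\qquad|\nabla^l(\theta,p)|\le C(l,\eps,K)\min\{1,t-t_0\}^{-l/2}\quad(l\ge1).
\]
\end{lemma}

\begin{proof}
While $|\theta|,|p|\le K+2$, we have $a=z(1+O(\eps^4))$ and $b=\sigma(1+O(\eps^4))$. The maximum principle for \eqref{ab} then gives $|\theta|,|p|\le K+1$.

In the variables $U=(\sigma\theta,\eps^{-9/2}\sigma)$, system \eqref{sys} takes the form
\[
\mathsf D\,\del_tU=\diver\big((\mathrm{Id}+Q(U))\nabla U\big),\qquad\mathsf D=\operatorname{diag}(1,\eps^4),\qquad|Q|\le C(K)\eps^{1/2},
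\]
with $Q$ smooth. This system is strongly parabolic. It is therefore locally well posed, and solutions continue as long as their derivatives stay bounded \cite{Am}. By scaling, it remains to prove interior estimates for a bounded smooth solution on a unit cylinder. We use Meyers' perturbation argument \cite{Me}.

The Caccioppoli inequality bounds $\nabla U$ in $L^2_{\rm loc}$. If $V$ is the product of $U$ with a cutoff function, then
\[
\mathsf D\,\del_tV-\Delta V=\diver(Q\nabla V+F)+F',\qquad|F|\le C,\quad|F'|\le C(1+|\nabla U|).
\]
The operator $\nabla(\nu\del_t-\Delta)^{-1}\diver$ is bounded on $L^3$ and $L^6$ of space-time, and rescaling time shows that its norms do not depend on $\nu>0$. So the term $Q\nabla V$ can be absorbed when $\eps$ is small. Locally, $\nabla(\nu\del_t-\Delta)^{-1}$ maps $L^2$ to $L^3$ and $L^3$ to $L^6$. Two steps thus bound $\nabla U$ in $L^6_{\rm loc}$. As $6>d+2$, the parabolic Poincar\'e inequality and Campanato's criterion give a H\"older bound for $U$. Schauder estimates then bound all derivatives.
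\end{proof}

\subsection{Parameters and data}
Fix an odd function $W\in C_c^\infty(\R)$, supported in $\{1\le|y|\le2\}$ and nonnegative for $y>0$, with $\int_1^2W(y)\,dy/y=\pi$. Set
\[
\gamma(t)=\del_y\big(e^{t\del_y^2}W\big)(0)=\int_1^2\frac yt\,\frac{e^{-y^2/4t}}{\sqrt{4\pi t}}\,W(y)\,dy .
\]
Then
\begin{equation}\label{gamma}
0<\gamma(t)\le Ct^{-3/2}e^{-1/4t},\qquad\int_0^\infty\frac{\gamma(t)}{\sqrt{4\pi t}}\,dt=1 .
\end{equation}
For a large number $A$, let
\[
G=e^A,\qquad\lambda=G^{1/30},\qquad\tau=1/A,\qquad\tau'=\lambda^2\tau,\qquad I=[\tau,\tau'].
\]

\emph{We choose $A$ first and $\eps$ afterwards.} Until the end of section \ref{sec:reduction}, constants $C$ depend only on $W$, and constants $C_A$ may also depend on $A$. We write $X\lesssim Y$ for $X\le A^CY$; any such factor $A^C$ is eventually smaller than any fixed positive power of $\lambda$. The symbol $o(1)$ denotes a quantity that tends to zero as $\eps\to0$ with $A$ fixed, uniformly in all other parameters.

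The sequence of pulses is $g(t)=A\sum_{i\in\Z}\lambda^i\gamma(\lambda^{2i}t)$. On $I$, by \eqref{gamma}, the $i$-th term of the sum is at most $C\lambda^{-2i}t^{-3/2}$ for $i\ge1$, and at most $C\lambda^ie^{-A/5}=C\lambda^{i-6}$ for $i\le-1$. Therefore
\begin{equation}\label{g}
A\gamma\le g\le A\gamma+CA\lambda^{-2}t^{-3/2}\quad\text{on }I,\qquad\int_Ig\,(1+t^{-1/2})\,dt\le CA .
\end{equation}

Let $k_0=\lceil1/\eps\rceil$, and define $1$-periodic functions by
\[
\theta^0(y)=\tfrac12-y\quad(0<y<1),\qquad p^0(y)=A\sum_{i\ge k_0}W(\eps^2\lambda^iy)\quad(|y|\le\tfrac12).
\]
The terms of the sum have disjoint supports inside $(-\frac14,\frac14)$. Thus $p^0$ is odd and $|p^0|\le CA$. Let
\[
\Theta=e^{t\del_y^2}\theta^0,\qquad P=e^{\eps^{-4}t\del_y^2}p^0,\qquad t_k=\lambda^{-2k}\tau .
\]

For $k\ge2k_0$, the \emph{variables of scale $k$} are obtained by multiplying lengths by $\lambda^k$ and times by $\lambda^{2k}$. In these variables the period is $L=\lambda^k\ge1/\eps$, and $[t_k,t_{k-1}]$ becomes $I$. Moreover $\del_y\Theta=h-1/L$, where $h(y,t)$ is the heat kernel of $\R/L\Z$.

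In the same variables, $P(y,t)=(e^{t\del_y^2}\tilde W)(\eps^2y)$, where $|\tilde W|\le CA$ and $\tilde W=A\sum_{i\in\Z}W(\lambda^i\cdot)$ on $[-\lambda^{k_0},\lambda^{k_0}]$. Hence $g_\eps:=\eps^{-2}\del_yP$ satisfies, for $\lambda^{-2}\tau\le t\le\tau'$ and $|y|\le L/2$,
\begin{equation}\label{geps}
|g_\eps|\le CAt^{-1/2},\qquad|\del_tg_\eps|+\eps^{-2}|\del_yg_\eps|\le C_A,\qquad|g_\eps(y,t)-g(t)|\le o(1)(1+|y|).
\end{equation}

\subsection{The layer in mass coordinates}
We return to the original variables and fix $N>2k_0$. Let $(\bar\theta,\bar p)$ be the solution of \eqref{sys} for $t\ge t_N$, independent of $x_2$, whose value at time $t_N$ is $(\Theta,P)(y,t_N)$ at the point
\[
x_1=X(y,t_N):=y+\eps\int_0^yP(y',t_N)\,dy' .
\]
Since $P$ has mean zero, $X(\cdot,t_N)$ is a diffeomorphism of $\R/\Z$. Bars will denote quantities associated with this solution. We extend $X$ to $t>t_N$ as the flow of the velocity $\bar j/\bar\sigma$. The continuity equation gives $\del_yX=1/\bar\sigma$, and in the coordinates $(y,t)$ we have
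\begin{equation}\label{planar}
\del_t\bar\theta=\del_y\bar{\mathsf s},\qquad
\eps^4\del_t\bar p=\del_y\Big(\frac{\bar\sigma^2}{\bar\zeta}\del_y\bar p+\frac{\eps^4\,\bar{\mathsf s}}{\bar\sigma\bar\zeta}\Big),\qquad
\bar{\mathsf s}=\bar\sigma\del_y\bar\theta-\bar\zeta\bar\sigma^2\del_y\bar p .
\end{equation}

\begin{lemma}\label{layer}
For $t\ge t_N$ we have $|\del_y(\bar\theta-\Theta)|+\eps^{-2}|\del_y(\bar p-P)|\le o(1)\,t^{-1/2}$.
\end{lemma}

\begin{proof}
Let $[\,\cdot\,]$ be the $C^{1/2}$ seminorm in $y$, and set
\[
\|F\|_*=\sup_{t_N\le t\le T}\big(t^{1/2}\|F(t)\|_\infty+t^{3/4}[F(t)]\big).
\]
Put $V=(\del_y\bar\theta,\eps^{-2}\del_y\bar p)$ and $V^0=(\del_y\Theta,\eps^{-2}\del_yP)$, so that $\|V^0\|_*\le C_A$. By \eqref{planar},
\[
\del_tV_i=\nu_i\del_y^2(V_i+F_i),\qquad(\nu_1,\nu_2)=(1,\eps^{-4}),\qquad F=\eps\,\mathsf M(\bar\theta,\bar p)V,
\]
where the matrix function $\mathsf M$ is bounded in $C^1$ by $C_A$. Consequently $\|F\|_*\le C_A\eps(1+\|V\|_*)^2$, and
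\[
(V_i-V_i^0)(t)=\int_0^{t-t_N}\nu_i\del_y^2e^{\nu_is\del_y^2}F_i(t-s)\,ds .
\]
For $l=0,1$ we have the heat kernel bound
\[
\|\nu\del_y^{2+l}e^{\nu s\del_y^2}F\|_\infty\le Cs^{-1}(\nu s)^{-l/2}\min\{\|F\|_\infty,(\nu s)^{1/4}[F]\}.
\]
The range $s\ge t/2$ contributes at most $C\|F\|_*$ to $\|V-V^0\|_*$. The range $s\le t/2$ contributes to the supremum at time $t$ at most
\[
C\|F\|_*t^{-1/2}\int_0^t\min\{1,(\nu_is/t)^{1/4}\}\frac{ds}s\le C\|F\|_*t^{-1/2}|\ln\eps| .
\]
To an increment over a distance $r$ it contributes at most
\[
C\|F\|_*t^{-3/4}\int_0^\infty(\nu_is)^{1/4}\min\{1,r(\nu_is)^{-1/2}\}\frac{ds}s\le C\|F\|_*t^{-3/4}r^{1/2}.
\]
Thus $\|V-V^0\|_*\le C_A\eps|\ln\eps|(1+\|V\|_*)^2$. The left side is continuous in $T$ and vanishes at $T=t_N$. So it is at most $C_A\eps|\ln\eps|$ for all $T$.
\end{proof}

The estimate of Lemma \ref{layer} has the same form in the variables of any scale.

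\section{The model problem for one pulse}\label{sec:model}

In this section $y=(y_1,y_2)\in(\R/L\Z)^2$ with $L\ge\lambda$, and $t\in I$. The functions $h$ and $g_\eps$ depend on $(y_1,t)$, and $\|\cdot\|$ is the $L^2$ norm in $y$. For $\xi\in(2\pi/L)\Z^2$ we set $\hat f(\xi)=\int fe^{-i\xi\cdot y}dy$. Then $\|f\|^2=L^{-2}\sum|\hat f|^2$ and
\begin{equation}\label{conv}
\widehat{hf}(\xi)=\frac1L\sum_{\eta_1}e^{-t(\xi_1-\eta_1)^2}\hat f(\eta_1,\xi_2).
\end{equation}
Comparing sums with integrals, and using $t\le L^2$, we find
\begin{equation}\label{sums}
\|h\|_\infty\le\frac1{\sqrt{4\pi t}}+\frac1L,\qquad\|h\|_{L^2(dy_1)}\le Ct^{-1/4},\qquad\frac1L\sum_{\xi_1}R_1(\xi)\le|\xi_2| .
\end{equation}
Let $H$ be the heat kernel of $(\R/L\Z)^2$, and define the dipole $\ee=\ee_L=\del_1H(\cdot,\tau)$. It satisfies
\begin{equation}\label{dipole}
A/C\le\|\ee\|\le CA,\qquad\|\ee\|_\infty\lesssim1,\qquad(\del_1H)(\lambda y,\tau')=\lambda^{-3}\ee_{L/\lambda}(y).
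\end{equation}

\subsection{The linear equation}
Let $\mathcal L=\del_t-\Delta-ghR_1$ and $B(t)=\int_\tau^tg\|h\|_\infty\,ds$. By \eqref{gamma}, \eqref{g} and \eqref{sums}, we have $e^{B}\le CG$ on $I$. Define
\[
\|\psi\|_B^2=\sup_Ie^{-2B}\|\psi\|^2+\int_Ie^{-2B}\|\nabla\psi\|^2dt .
\]
If $\mathcal L\psi=\diver F+F'$, the energy estimate gives
\begin{equation}\label{energy}
\|\psi\|_B\le C\big(\|\psi(\tau)\|+\|e^{-B}F\|_{L^2_tL^2_y}+\|e^{-B}F'\|_{L^1_tL^2_y}\big).
\end{equation}

The amplification is only transient. Suppose $\mathcal L\psi=0$. The frequencies $\xi_2$ evolve independently, and by \eqref{sums} the operator $hR_1$ has norm at most $Ct^{-1/4}|\xi_2|^{1/2}$ on the frequency $\xi_2$. This frequency therefore grows at most by the factor $\exp(CA|\xi_2|^{1/2}-\xi_2^2(t-\tau))$. It follows that
\begin{equation}\label{transient}
\|\psi(t)\|\le C\|\psi(\tau)\|\qquad\text{for }t_*:=2A^4\le t\le\tau'.
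\end{equation}

Let $\Psi$ solve $\mathcal L\Psi=0$ with $\Psi(\tau)=\ee$, and set
\[
\mu_L=\int_\tau^{t_*}\!g\int\Psi R_1\Psi\,dy\,dt=\int_\tau^{t_*}g\,\|R\Psi\|^2dt .
\]
The dipole is amplified almost as much as \eqref{energy} allows.

\begin{lemma}\label{gain}
If $A$ is large, then $\lambda^{-1/16}G^2\le\mu_L\le\lambda^{1/16}G^2$ for all $L\ge\lambda$.
\end{lemma}

\begin{proof}
By \eqref{energy}, $\mu_L\lesssim G^2$, which gives the upper bound.

The function $f=-i\hat\Psi$ is real and odd in $\xi_1$, and $f(\xi,\tau)=\xi_1e^{-\tau|\xi|^2}$. For $\xi_1>0$, \eqref{conv} gives
\[
\del_tf=-|\xi|^2f+\frac gL\sum_{\eta_1>0}K_t(\xi_1,\eta_1)R_1(\eta_1,\xi_2)f(\eta_1,\xi_2),
\]
where $K_t(\xi_1,\eta_1)=e^{-t(\xi_1-\eta_1)^2}-e^{-t(\xi_1+\eta_1)^2}$ is positive and symmetric. By the Duhamel series, $f>0$ for $\xi_1>0$.

Let $\Lambda\ge2$, let $\mathcal I$ be the set of lattice frequencies in $[1,\Lambda]$, and let $\xi_2\in[\Lambda^2,\Lambda^2+1]$. Then $R_1(\eta_1,\xi_2)\ge(1+\Lambda^{-2})^{-1}$ for $\eta_1\in\mathcal I$. Denote by $\ell(t)$ the average of $\ln f(\xi_1,\xi_2,t)$ over $\xi_1\in\mathcal I$. We discard the terms with $\eta_1\notin\mathcal I$, and use the symmetry of $K_t$ together with $x+1/x\ge2$. This gives
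\[
\ell'\ge-C_\Lambda+A\gamma(t)\,b(t),\qquad b(t):=\frac1{(1+\Lambda^{-2})L\,\#\mathcal I}\sum_{\xi_1,\eta_1\in\mathcal I}K_t(\xi_1,\eta_1),
\]
and $\ell(\tau)\ge-C_\Lambda$.

If first $L\to\infty$ and then $\Lambda\to\infty$, the function $b(t)$ tends to $\frac1{2\pi}\int_\R e^{-tx^2}dx=(4\pi t)^{-1/2}$, locally uniformly in $t>0$. By \eqref{gamma}, we can therefore fix $T_1$ and $\Lambda$, independently of $A$, so that $\int_{1/T_1}^{T_1}\gamma b\,dt\ge0.999$ for all large $L$. For large $A$ we get $\ell\ge0.999A-C$ on $[T_1,T_1+1]$. By Jensen's inequality and summation over $\xi_2$, $\|R\Psi\|^2\ge e^{1.998A}/C$ on this interval. So $\mu_L\ge e^{1.998A}/C$, which exceeds $\lambda^{-1/16}G^2=e^{(2-1/480)A}$ for large $A$.
\end{proof}

The amplified dipole also remains localized.

\begin{lemma}\label{local}
Let $\xi\in(2\pi/L)\Z^2$ and $\omega=e^{-i\xi\cdot y}-1$. For $\tau\le t\le t_*$,
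\[
\|\omega\Psi\|+\|\omega R\Psi\|\lesssim G|\xi|^{1/2},\qquad\big\||y_1|\Psi\big\|\le C_A ,
\]
where $|y_1|$ is the distance to $0$ in $\R/L\Z$.
\end{lemma}

\begin{proof}
We may assume $0<|\xi|\le1$. Duhamel's formula for the heat equation, \eqref{conv} and the Cauchy--Schwarz inequality give
\[
\Big(\frac1L\sum_{\eta_2}\sup_{\eta_1}|\hat\Psi(\eta,t)|^2\Big)^{1/2}\lesssim1+\int_\tau^tg\,\|h\|_{L^2(dy_1)}\|\Psi\|\,ds\lesssim e^{B(t)} .
\]
Since $|R(\eta-\xi)-R(\eta)|\le C\min\{1,|\xi|/|\eta|\}$, we also have $L^{-1}\sum_{\eta_1}|R(\eta-\xi)-R(\eta)|^2\le C|\xi|$. Together these bound the commutator:
\[
\|[\omega,R]\Psi(t)\|\lesssim e^{B(t)}|\xi|^{1/2}.
\]
Now $\|\omega\ee\|\lesssim|\xi|$ and
\[
\mathcal L(\omega\Psi)=gh[\omega,R_1]\Psi-2\nabla\omega\cdot\nabla\Psi-\Psi\Delta\omega .
\]
So \eqref{energy} on $[\tau,t_*]$ gives the bound for $\omega\Psi$. The bound for $\omega R\Psi=R(\omega\Psi)+[\omega,R]\Psi$ follows.

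For the last claim, we test $\mathcal L\Psi=0$ with $|y_1|^2\Psi$ and use $|y_1|h\le C$. This yields $\frac12\frac d{dt}\||y_1|\Psi\|^2\le\|\Psi\|^2+Cg\|\Psi\|\,\||y_1|\Psi\|$.
\end{proof}

\subsection{The nonlinear equation}
The relevant amplitudes form the interval
\[
\mathcal D=\big[\lambda^{3-1/16}G^{-2},\ \lambda^{3+1/16}G^{-2}\big].
\]

\begin{lemma}\label{pulse}
Let $A$ be large, and then let $\eps$ be small. Assume that $L\ge\lambda^2$ and that both $\delta$ and $\delta'=\lambda^{-3}\mu_L\delta^2$ belong to $\mathcal D$. Let $\varphi$ be smooth and even in $y_2$, and suppose that
\begin{equation}\label{model}
\mathcal L\varphi=\diver(g_\eps\varphi R\varphi)+\mathcal E,\qquad\|\mathcal E\|_{L^2(I;H^{-1})}=o(1).
\end{equation}
Suppose also that $\varphi(\tau)=\delta(m\ee+r)$ with $\frac12\le m\le2$ and $\|r\|\le2\lambda^{-1/4}$. Then $\sup_I\|\varphi\|\le\lambda^{-20}$, and there is $m'$ such that
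\[
|m'-m^2|\le\tfrac1{10},\qquad\big\|\varphi(\lambda\,\cdot,\tau')-\delta'm'\ee_{L/\lambda}\big\|\le\lambda^{-1/3}\delta' .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: expansion to second order.}
Let $\mathcal Q(\varphi_1,\varphi_2)$ be the solution of $\mathcal L\mathcal Q=\diver(g_\eps\varphi_1R\varphi_2)$ that vanishes at $t=\tau$. Ladyzhenskaya's inequality $\|f\|_{L^4}^4\le C\|f\|^2(\|\nabla f\|^2+L^{-2}\|f\|^2)$ and \eqref{energy} imply
\[
\|\mathcal Q(\varphi_1,\varphi_2)\|_B\lesssim G\|\varphi_1\|_B\|\varphi_2\|_B .
\]
Let $\psi$ solve $\mathcal L\psi=0$ with $\psi(\tau)=m\ee+r$. Then $\varphi=\delta\psi+\mathcal Q(\varphi,\varphi)+o(1)$ in the norm $\|\cdot\|_B$. Since $G\delta\le\lambda^{-26}$, a continuity argument in the final time gives $\|\varphi\|_B\lesssim\delta$, and hence $\sup_I\|\varphi\|\le\lambda^{-20}$. Substituting twice, we get $\|\varphi-\delta\psi-\delta^2\mathcal Q(\psi,\psi)\|_B\lesssim G^2\delta^3$. By \eqref{transient} and $G^3\delta^2\le1$,
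\begin{equation}\label{second}
\|\varphi(\tau')-\delta^2\mathcal Q(\psi,\psi)(\tau')\|\lesssim\delta .
\end{equation}

On $[t_*,\tau']$ the function $B$ increases by at most $C$. By \eqref{transient}, the energy estimate and Ladyzhenskaya's inequality on this interval, the part of the source $\diver(g_\eps\psi R\psi)$ with $t>t_*$ contributes $\lesssim1$ to $\|\mathcal Q(\psi,\psi)(\tau')\|$. So \eqref{second} remains true with $\mathcal Q(\psi,\psi)$ replaced by the solution $\chi$ of
\[
\mathcal L\chi=\diver F,\qquad\chi(\tau)=0,\qquad F=1_{\{t\le t_*\}}\,g_\eps\psi R\psi .
\]

\emph{Step 2: the source.}
We have $\|F(t)\|_{L^1}\lesssim G^2$, and $\psi=m\Psi+\tilde\psi$ with $\|\tilde\psi\|\le CG\lambda^{-1/4}$. We expand $F$ accordingly and apply Lemma \ref{local} to the three terms that contain $\Psi$. This gives
\begin{equation}\label{source}
|\hat F(\xi,t)-\hat F(0,t)|\lesssim G^2\big(|\xi|^{1/2}+\lambda^{-1/2}\big).
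\end{equation}
The component $F_2$ is odd in $y_2$, so $\hat F_2(0,t)=0$. Let $\mu=\int_I\hat F_1(0,t)\,dt$. By \eqref{geps} and the last claim of Lemma \ref{local}, $\int(g_\eps-g)\Psi R_1\Psi\,dy=o(1)$ for $t\le t_*$. Hence
\begin{equation}\label{mu}
|\mu-m^2\mu_L|\lesssim G^2\lambda^{-1/4}.
\end{equation}

\emph{Step 3: the new dipole.}
We claim that
\begin{equation}\label{chi}
\|\chi(\tau')-\mu\,\del_1H(\tau')\|\lesssim G^2\lambda^{-5/2}.
\end{equation}
We start from Duhamel's formula
\begin{equation}\label{duhamel}
\hat\chi(\xi,t)=\int_\tau^te^{-|\xi|^2(t-s)}\Big(i\xi\cdot\hat F+g\,\widehat{hR_1\chi}\Big)(\xi,s)\,ds .
\end{equation}
By \eqref{source}, at $t=\tau'$ the term containing $F$ differs from $i\mu\xi_1e^{-\tau'|\xi|^2}$ by
\[
\lesssim G^2|\xi|\big(|\xi|^{1/2}+\lambda^{-1/2}+|\xi|^2\big)e^{-\tau'|\xi|^2/2}.
\]
The corresponding $L^2$ norm is $\lesssim G^2\lambda^{-5/2}$.

For the other term, let $\mathcal N(\xi_2,t)=L^{-1}\sum_{\xi_1}R_1(\xi)|\hat\chi(\xi,t)|$. By \eqref{conv}, $|\widehat{hR_1\chi}|\le\mathcal N$. Since $R_1(\xi)|\xi|\le|\xi_2|^{3/2}|\xi|^{-1/2}$, we have
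\[
\frac1L\sum_{\xi_1}R_1(\xi)|\xi|e^{-s\xi_1^2}\le C|\xi_2|^{3/2}s^{-1/4}\qquad(0<s\le L^2).
\]
Thus \eqref{duhamel} and \eqref{sums} imply
\[
\mathcal N(\xi_2,t)\le\int_\tau^te^{-\xi_2^2(t-s)}\Big(C|\xi_2|^{3/2}(t-s)^{-1/4}\|F(s)\|_{L^1}+|\xi_2|\,g(s)\,\mathcal N(\xi_2,s)\Big)ds .
\]
By Gr\"onwall's lemma and \eqref{g},
\[
\mathcal N(\xi_2,t)\lesssim G^2|\xi_2|^{3/2}\exp\big(CA|\xi_2|-\xi_2^2(t-t_*)\big).
\]
At $t=\tau'$, the second term of \eqref{duhamel} is therefore
\[
\lesssim G^2|\xi_2|^{3/2}e^{-\tau'\xi_2^2/2}\int_Ig(s)\,e^{-\xi_1^2(\tau'-s)}ds .
\]
Its $L^2$ norm is $\lesssim G^2(\tau')^{-1}\int_Ig(s)(\tau'-s)^{-1/4}ds$. As $g\le CAs^{-3/2}$, this is $\lesssim G^2\lambda^{-5/2}$, and \eqref{chi} is proved.

\emph{Step 4: rescaling.}
The map $f\mapsto f(\lambda\,\cdot)$ divides $L^2$ norms by $\lambda$. Let $m'=\mu/\mu_L$. From \eqref{dipole}, \eqref{second}, \eqref{chi} and Lemma \ref{gain},
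\[
\frac1{\delta'}\big\|\varphi(\lambda\,\cdot,\tau')-\delta'm'\ee_{L/\lambda}\big\|\lesssim\frac{\delta}{\lambda\delta'}+\frac{G^2}{\mu_L}\lambda^{-1/2}\le2\lambda^{-7/16}.
\]
By \eqref{mu}, $|m'-m^2|\lesssim\lambda^{-3/16}$. Both conclusions follow for large $A$.
\end{proof}

\section{Reduction to the model problem}\label{sec:reduction}

Let $(\theta,p)$ be a smooth solution of \eqref{sys} on $\T^2\times[t_N,\infty)$, even in $x_2$, with $|\theta|,|p|\le C_A$. We compare it with the planar layer in the coordinates $x=(X(y_1,t),y_2)$, and set
\[
\phi=\theta-\bar\theta,\qquad\rho=\sigma/\bar\sigma=1+\eps^4q .
\]
Note that $|\phi|\le C_A$ and $|\rho-1|\le C_A\eps$.

Define amplitudes by $\delta_{2k_0}=\lambda^3G^{-2}$ and $\delta_k=(\lambda^3\delta_{k-1}/\mu_{\lambda^k})^{1/2}$ for $k>2k_0$. By Lemma \ref{gain} and induction, $\delta_k$ is the geometric mean of two elements of $\mathcal D$. Hence
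\[
\delta_k\in\mathcal D,\qquad\delta_{k-1}=\lambda^{-3}\mu_{\lambda^k}\delta_k^2 .
\]
In the variables of scale $k$, we decompose $\phi(\tau)=\delta_k(m_k\ee+r_k)$ with $r_k$ orthogonal to $\ee$. We call the solution \emph{admissible at scale $k$} if $\frac12\le m_k\le2$ and, in these variables,
\begin{equation}\label{adm}
\|r_k\|\le\lambda^{-1/4},\qquad\|\eps^2q(\tau)\|\le1 .
\end{equation}

\begin{lemma}\label{step}
Let $A$ be large, and then let $\eps$ be small, both independently of $k$ and $N$. Suppose that $2k_0<k\le N$, that $q=0$ at time $t_N$, and that the solution is admissible at the scales $N,\dots,k$. Then \eqref{adm} holds at scale $k-1$, and $|m_{k-1}-m_k^2|\le\frac15$.
\end{lemma}

\begin{proof}
We use the variables of scale $k$. Let $I'=I$ if $k=N$, and $I'=[\lambda^{-2}\tau,\tau']$ otherwise. By admissibility, $\|\phi\|\le1$ and $\|\eps^2q\|\le1$ at the left endpoint of $I'$.

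\emph{Step 1: equations for the perturbation.}
In the coordinates $(y,t)$, a conservation law $\del_tf+\diver_xF=0$ becomes
\[
\del_t(f/\bar\sigma)+\del_1(F_1-f\bar j/\bar\sigma)+\del_2(F_2/\bar\sigma)=0 .
\]
Let $u=(j_1-\rho\bar j,\ j_2/\bar\sigma)$, $S=(\mathsf s_1,\mathsf s_2/\bar\sigma)$ and $\bar S=(\bar{\mathsf s},0)$. From \eqref{sys} and \eqref{planar} we obtain
\[
\del_t\rho+\diver u=0,\qquad\del_t(\rho\phi)+\diver(\phi u)=\diver(S-\rho\bar S)+\eps^4\bar S\cdot\nabla q-u_1\del_1\bar\theta .
\]
Put $M=\operatorname{diag}(\bar\sigma,1/\bar\sigma)$, $e_1=(1,0)$ and $\bar g=\eps^{-2}\bar\sigma\del_1\bar p$. Then $\nabla\sigma=\bar\sigma(\eps^4\nabla q-\eps^3\rho\bar ge_1)$, and the flux laws in \eqref{sys} give
\begin{align*}
S-\rho\bar S&=M\Big(\nabla\phi+\eps^3\frac\zeta\rho\nabla q-\eps^3\bar g\phi\,e_1\Big)-\eps^4q\bar S,\\
u&=-\frac{\bar\sigma}\zeta M\Big(\nabla q+\frac{\bar g\rho\phi}{\bar\zeta}e_1\Big)+\frac\eps\zeta(S-\rho\bar S)-\frac{\eps^2\rho\phi}{\zeta\bar\zeta}\bar S .
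\end{align*}
By Lemma \ref{layer}, $\bar g=g_\eps+o(1)$, $\del_1\bar\theta=h+o(1)$ and $|\bar S|\le C_A$, uniformly on $I'$. Setting $\varphi=\rho\phi$, we arrive at
\begin{gather}
\eps^4\del_tq+\diver u=0,\qquad u=-\nabla q-g_\eps\varphi\,e_1+E_1,\label{qeq}\\
\del_t\varphi+\diver(\phi u)=\Delta\phi-hu_1+\diver E_2+E_3,\label{phieq}
\end{gather}
with the pointwise bounds
\[
|E_i|\le o(1)Z,\qquad Z:=|\phi|+|\nabla\phi|+\eps^2|q|+|\nabla q| .
\]

\emph{Step 2: energy bounds.}
We test \eqref{qeq} with $q$ and \eqref{phieq} with $\phi$. The transport term cancels by the continuity equation for $\rho$, and we find
\begin{align}
\frac d{dt}\|\eps^2q\|^2+\|\nabla q\|^2&\le\|g_\eps\varphi\|^2+o(1)\|Z\|^2,\label{qen}\\
\frac d{dt}\int\rho\phi^2+2\|\nabla\phi\|^2&\le C_A\|\phi\|\|Z\|+o(1)\|Z\|^2 .\notag
\end{align}
Adding these and applying Gr\"onwall's lemma gives
\[
\sup_{I'}\big(\|\phi\|+\|\eps^2q\|\big)+\int_{I'}\|Z\|^2dt\le C_A .
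\]
Thus $u$ is bounded in $L^2_tL^2_y$, and the $E_i$ are $o(1)$ in that space. Since $|\phi|\le C_A$, \eqref{phieq} and \eqref{geps} show that $\del_t(g_\eps\varphi)$ is bounded in $L^2(I';H^{-1})$.

\emph{Step 3: elimination of $q$.}
Let $\Pi$ be the projection onto the frequencies $|\xi|\ge\eps$, and set
\[
q^*=\Pi(-\Delta)^{-1}\del_1(g_\eps\varphi),\qquad\tilde q=\Pi q-q^* .
\]
By Step 2, $\sup_{I'}\|q^*\|+\|\del_tq^*\|_{L^2_tL^2_y}\le C_A/\eps$. From \eqref{qeq},
\[
\eps^4\del_t\tilde q-\Delta\tilde q=-\eps^4\del_tq^*-\Pi\diver E_1 .
\]
Since $\eps\|\tilde q\|\le\|\nabla\tilde q\|$, we deduce
\[
\frac d{dt}\|\eps^2\tilde q\|^2+\|\nabla\tilde q\|^2\le\big(\eps^3\|\del_tq^*\|+\|E_1\|\big)^2,
\]
and the integral of the right side over $I'$ is $o(1)$.

We have $\|\eps^2\tilde q(\tau)\|=o(1)$. For $k=N$ this holds because $q(\tau)=0$. For $k<N$ it follows from the damping $\|\nabla\tilde q\|^2\ge\eps^{-2}\|\eps^2\tilde q\|^2$ on $[\lambda^{-2}\tau,\tau]$. Therefore $\nabla\tilde q=o(1)$ in $L^2(I;L^2)$. As $\nabla q^*+\Pi(g_\eps\varphi)e_1=\Pi R(g_\eps\varphi)$, we conclude that
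\[
\Pi u=-\Pi R(g_\eps\varphi)+o(1)\quad\text{in }L^2(I;L^2).
\]
The field $R(g_\eps\varphi)-g_\eps R\varphi$ has divergence $-\del_1g_\eps\,R_1\varphi$ and curl $-\del_1g_\eps\,R_2\varphi$. By \eqref{geps} its gradient has norm at most $C_A\eps^2$, so its image under $\Pi$ has norm at most $C_A\eps$. Hence $u':=u+g_\eps R\varphi$ is bounded in $L^2(I;L^2)$, and $\Pi u'=o(1)$ in that space.

For the low frequencies we use Bernstein's inequality and $L\ge1/\eps$:
\[
\|(1-\Pi)u'\|_\infty\le C\eps\|u'\|,\qquad\sup_{y_1}\|(1-\Pi)u'\|_{L^2(dy_2)}\le C\eps^{1/2}\|u'\| .
\]
The function $\phi$ is bounded in $L^2\cap L^\infty$, and $h$ is bounded in $L^2(dy_1)\cap L^\infty$. So $\phi u'$ and $hu'$ are $o(1)$ in $L^2(I;L^2)$.

\emph{Step 4: conclusion.}
By \eqref{geps}, $h(g_\eps-g)=o(1)$ uniformly. Moreover $|\varphi-\phi|\le C_A\eps|\phi|$ and $|\nabla(\varphi-\phi)|\le C_A\eps Z$. Inserting $u=-g_\eps R\varphi+u'$ into \eqref{phieq}, we see that $\varphi$ satisfies \eqref{model}.

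Lemma \ref{pulse} now applies with $\delta=\delta_k$, $\delta'=\delta_{k-1}$ and $m=m_k$. It gives
\[
\|(m_{k-1}-m')\ee_{L/\lambda}+r_{k-1}\|\le\lambda^{-1/3}+o(1).
\]
By orthogonality and \eqref{dipole}, $\|r_{k-1}\|\le\lambda^{-1/4}$ and $|m_{k-1}-m_k^2|\le\frac15$. Finally, \eqref{qen} and $\|\varphi\|\le\lambda^{-20}$ give $\|\eps^2q(\tau')\|\le2$. In the variables of scale $k-1$ this norm is at most $2/\lambda\le1$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{Choice of the parameters}
Exchanging species $1$ and $2$ if necessary, we may assume $f_1<f_2$. Fix $A$ as above, and let $K=1+A\|W\|_\infty$. Multiplying all the $f_i$ by one constant only rescales time, so we may normalize $f_1+f_2=2\eps^4$.

If $|\theta|,|p|\le K+1$, then $a=\eps^4(1+O(\eps))$ and $b=1+O(\eps)$. We fix $\eps$, depending only on $f_2/f_1$, so small that the preceding lemmas apply and that these values $(a,b)$ lie in a compact subset of $(f_1,f_2)\times(f_2,2)$. If $f_3>2$, then \eqref{roots} turns every such solution of \eqref{sys} into a solution of \eqref{mass}--\eqref{MS} that is bounded away from zero. In the original units, the condition $f_3>2$ reads
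\[
D_{12}<D_*:=\eps^4\big(D_{13}^{-1}+D_{23}^{-1}\big)^{-1}.
\]
From now on constants may depend on $A$, $\eps$ and the $D_{ij}$, but not on $N$.

\subsection{A shooting argument}
Let $N>2k_0$ and $m\in[\frac12,2]$. At time $t_N$ we prescribe $q=0$ and, in the variables of scale $N$, $\phi=\delta_Nm\,\ee$. These data are smooth, even in $x_2$, and satisfy $|\theta|,|p|\le K$. Lemma \ref{smooth} provides a global solution, which is even in $x_2$ by uniqueness. Each $m_k$ is a continuous function of $m$.

We claim that for $k=N,\dots,2k_0$ there is a closed interval of values of $m$ on which the solution is admissible at the scales $N,\dots,k$, and on which $m_k$ takes both values $\frac12$ and $2$. For $k=N$ this is clear. Suppose it holds for some $k>2k_0$. By Lemma \ref{step}, \eqref{adm} holds at scale $k-1$ on the whole interval, and $m_{k-1}$ takes a value below $\frac12$ and a value above $2$. By continuity, $m_{k-1}$ maps some closed subinterval onto $[\frac12,2]$. This proves the claim.

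For each $N$ we thus obtain a solution $(\theta^N,p^N)$ that is admissible at the fixed scale $2k_0$. Let $\langle\cdot\rangle$ denote the average in the second space variable. Since $\|\langle\ee_L\rangle\|\lesssim L^{-1/2}$, admissibility and \eqref{dipole} give $\|\phi-\langle\phi\rangle\|\ge\delta_{2k_0}$ at that scale. The planar layer does not depend on $x_2$, and $\frac12\le\del_yX\le2$. Hence
\begin{equation}\label{nonplanar}
\big\|\theta^N-\langle\theta^N\rangle\big\|_{L^2(\T^2)}\ge1/C\qquad\text{at time }t_{2k_0}.
\end{equation}

\subsection{Passage to the limit}
Let $\cc^N$ be the corresponding concentrations, and let $X^0(y)=y+\eps\int_0^yp^0$. As $N\to\infty$, the data $(\theta^N,p^N)(t_N)$ converge in $L^2$ to $(\theta^0,p^0)\circ(X^0)^{-1}(x_1)$. Let $\cc^0$ be the associated concentrations. They are smooth for $x_1\ne0$, with $|\nabla\cc^0|\le C/|x_1|$ for $|x_1|\le\frac12$.

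For a weak solution $\cc$ and a Lipschitz map $v:\T^2\to\Sigma$, Lemma \ref{coercive} gives
\begin{equation}\label{diss}
\frac d{dt}\int\hh(\cc|v)+\frac\kappa2\int|\nabla\cc|^2\le C\int|\nabla v|^2 .
\end{equation}
With $v$ constant, this bounds $\nabla\cc^N$ and $J^N$ in $L^2(\T^2\times(t_N,\infty))$. By Lemma \ref{smooth}, a subsequence converges, with all derivatives and locally uniformly in $t>0$, to a solution $\cc$ that satisfies (i) and (ii).

The bound on the fluxes gives $\|\cc^N(t)-\cc^N(t_N)\|_{H^{-1}}\le C\sqrt t$, so $\cc(t)\to\cc^0$ in $H^{-1}$ as $t\to0$. Since $\cc\in L^2_tH^1_x\cap H^1_tH^{-1}_x\subset C_tL^2_x$ on bounded time intervals, $\cc$ is a weak solution with data $\cc^0$.

To prove (iii), let $t$ be small. In \eqref{diss}, take $v=\cc^0$ for $|x_1|\ge\sqrt t$, and interpolate linearly in between. Then $\int|\cc^0-v|^2\le C\sqrt t$ and $\int|\nabla v|^2\le C/\sqrt t$, so that $\int_0^{2t}\|\nabla\cc\|_{L^2}^2\le C\sqrt t$. Interpolating with (ii), we obtain
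\[
\int_t^{2t}\|\nabla\cc\|_{L^\beta}^2\,ds\le Ct^{1/\beta}\qquad(2\le\beta<\infty).
\]
Summation over dyadic values of $t$ gives (iii).

Finally, $\cc^0$ does not depend on $x_2$, whereas $\cc$ does, by \eqref{nonplanar}. Every translate $\cc(x_1,x_2+s,t)$ is a weak solution with data $\cc^0$ and satisfies (i)--(iii). The translations that fix $\cc$ form a proper closed subgroup of $\R/\Z$, which is finite. So there is a continuum of distinct translates. \qed

\section{Discussion of the hypotheses}\label{sec:disc}

\emph{The coefficients.} The assumption $D_{13}\ne D_{23}$ cannot be dropped. If $n=3$ and $D_{13}=D_{23}$, the system is triangular \cite{BGS}, and weak solutions are unique for all data. Indeed, $J_3=-D_{13}\nabla c_3$, so $c_3$ solves the heat equation, and
\[
-\nabla c_1=\Big(\frac{1-c_3}{D_{12}}+\frac{c_3}{D_{13}}\Big)J_1+\Big(\frac1{D_{12}}-\frac1{D_{13}}\Big)c_1J_3 .
\]
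The difference $w$ of two first components therefore solves $\del_tw=\diver(\nu\nabla w+wV)$, where $\nu$ lies between positive constants and $V\in L^2$. Testing with $\max\{-1,\min\{w/s,1\}\}$ and letting $s\to0$ gives $w=0$.

\emph{Integrability of the fluxes.} In the preprint \cite{GHJ}, Definition 2 and Theorem 2 state weak--strong uniqueness, for a class that includes \eqref{mass}--\eqref{MS}, under the condition $\nabla\bcc\in L^2(0,T;L^\beta)$ with $\beta>d$. For finite $\beta$, the Gagliardo--Nirenberg step used there produces the time exponent $2\beta/(\beta-d)$ of Theorem \ref{unique}(b) in place of $2$. Theorem \ref{main}(iii) shows that, on the torus, the time exponent $2$ is sufficient only for $\beta=\infty$.

\emph{What is not covered.} The construction needs a direction along the layer, and it says nothing about $d=1$. The threshold $D_*$ given by the proof is extremely small, and we make no claim about coefficients of comparable size. For continuous data, Theorem \ref{unique} and Corollary \ref{cont} show that uniqueness holds initially and persists as long as the solution stays continuous. Whether continuity can be lost in finite time, for $n\ge4$ and general coefficients, is not decided here.

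\end{document}
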